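\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Grushin type operators with arbitrary coefficients]
{Sharp spectral multipliers for Grushin type operators with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"ormander type multiplier theorem on $L^p(\R^{d_1}\times\R^{d_2})$,
$1<p<\infty$, for every operator $-\Delta_x-\sum a_{kl}(x)\partial_{y_k}\partial_{y_l}$
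with a locally integrable positive semidefinite matrix $a$. The constants do not depend
on $a$, and no regularity, growth or doubling condition is assumed. For all scalar and
diagonal $a$ we obtain the Euclidean smoothness condition $s>(d_1+d_2)|1/p-1/2|$, which is
sharp. For general $a$ this condition fails: if $d_1\ge3$ and $d_2\ge2$, the largest
threshold is comparable to $d_1d_2$.
\end{abstract}

\maketitle

\section{Introduction}

On $L^2(\R^{d_1}\times\R^{d_2})$, with Lebesgue measure, we study the Grushin type operators
\begin{equation}\label{eqL}
L=L_a=-\Delta_x-\sum_{k,l=1}^{d_2}a_{kl}(x)\,\partial_{y_k}\partial_{y_l}.
\end{equation}
The \emph{coefficient} $a$ is any locally integrable function on $\R^{d_1}$ with values in
the real positive semidefinite matrices. Chen and Sikora \cite{CS} proved a spectral
multiplier theorem for $a=VI$ with $V(x)=\sum_j|x_j|$, and asked for a sharp theorem when
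$V(x)=\sum_j|x_j|^\sigma$, $\sigma>0$. We show that a multiplier theorem holds for
\emph{all} operators \eqref{eqL}, uniformly in $a$. We also show that the critical order is
half the topological dimension $d=d_1+d_2$ for \emph{every} non-zero scalar coefficient.

The operator $L$ has a natural non-negative self-adjoint realization, recalled in
Section~\ref{sec2}. Thus $F(L)$ is bounded on $L^2$ for each bounded Borel function $F$, and
the question is how much smoothness of $F$ makes it bounded on $L^p$. We take $F$ continuous
on $(0,\infty)$, fix a non-zero $\eta\in C_c^\infty(0,\infty)$, and for $s>0$ put
\[
\|F\|_{q,s}=\sup_{t>0}\|\eta\,\delta_tF\|_{W_q^s},
\]
where $\delta_tF(\lambda)=F(t\lambda)$ and $\|G\|_{W^s_q}=\|(I-d_\lambda^2)^{s/2}G\|_q$.
The \emph{threshold} $\varsigma(L)$ is the infimum of those $s$ for which
$\|F(L)\|_{p\to p}\le C_p\|F\|_{\infty,s}$ for all $F$ and all $1<p<\infty$.

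If $a=VI$ and $V$ is comparable to $|x|^\sigma$, Gaussian heat kernel bounds give
$\varsigma(L)\le Q/2$, where $Q=d_1+(1+\sigma/2)d_2$ is the homogeneous dimension
\cite{RS,DOS}; see \cite{DS} for an approach through nilpotent groups. Hebisch \cite{He93}
and M\"uller and Stein \cite{MS} found that on Heisenberg groups the topological dimension
replaces $Q$. For Grushin operators the value $d/2$ was obtained for $V=|x|^2$ in
\cite{MaS,MM}, and for $V=\sum_j|x_j|$ with $d_1\ge d_2/2$ in \cite{CS}. Dall'Ara and
Martini obtained it for perturbations of $\sum_j|x_j|^\sigma$ with $\sigma>1$ and
$d_1\ge\sigma d_2/2$ \cite{DM1}, and in the plane for regular doubling single-well
coefficients \cite{DM2,DM3}. In \cite{DM2} they ask whether $d/2$ is the threshold of every
Grushin operator with $V$ of power type. Recently Han and Yang \cite{HY} reached $d/2$ on
the Engel group, whose sub-Laplacian has the form \eqref{eqL} with a non-diagonal $a$. All
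these sharp results rest on a doubling geometry and on detailed spectral information about
one-dimensional Schr\"odinger operators. Without doubling, results are known for special
coefficients arising from solvable Lie groups, see \cite{He00,HS,Gn}.

\bigskip

We write $S[\xi]=\sum S_{kl}\xi_k\xi_l$ for a symmetric matrix $S$. Our first result concerns
coefficients that involve only finitely many directions. By this we mean that there are
non-zero vectors $v_1,\dots,v_M\in\R^{d_2}$, functions $V_k\ge0$ and a constant $K$ such that
\begin{equation}\label{eqH}
\sum_{k=1}^MV_k(x)(v_k\cdot\xi)^2\le a(x)[\xi]\le K\sum_{k=1}^MV_k(x)(v_k\cdot\xi)^2
\end{equation}
for all $x$ and $\xi$. Every scalar or diagonal coefficient satisfies \eqref{eqH} with
$M=d_2$ and $K=1$.

\begin{theorem}\label{thm1}
Assume \eqref{eqH}. If $1<p<\infty$ and $s>d\,|1/p-1/2|$, then
\begin{equation}\label{eqMH}
\|F(L)\|_{p\to p}\le C\,\|F\|_{\infty,s}.
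\end{equation}
The constant depends on $a$ only through $M$ and $K$.
\end{theorem}

As far as the threshold is concerned, this answers the questions of \cite{CS} and \cite{DM2}.
It also applies when there is no finite homogeneous dimension. For instance, $V$ may be
$e^{-1/|x|}$, or $\exp(e^{|x|})$, or the indicator function of a measurable set. Our second
result has no hypothesis on the coefficient.

\begin{theorem}\label{thm2}
Let $N=(d_1+4)(d_2+1)$ and let $a$ be any coefficient. Then
\[
\|F(L)\|_{p\to p}\le C_p\,\|F\|_{2,N},\qquad 1<p<\infty.
\]
If $\kappa\ge N$, the Bochner--Riesz means $(1-tL)_+^\kappa$ are bounded on $L^p$ for
$1\le p\le\infty$, uniformly in $t>0$. None of the bounds depends on $a$.
\end{theorem}

The different orders in the two theorems reflect a real difference between the two classes.

\begin{theorem}\label{thm3}
{\rm(i)} If $a(x)$ is invertible on a set of positive measure, then \eqref{eqMH} fails for
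$s<d\,|1/p-1/2|$.

{\rm(ii)} If $d_1\ge3$ and $d_2\ge2$, there is a smooth, everywhere positive definite
coefficient $a$ such that
\[
\varsigma(L_a)\ge\frac{d_2(d_1+1)}2-1>\frac d2 .
\]
\end{theorem}

So Theorem~\ref{thm1} is sharp for each $p$, condition \eqref{eqH} cannot be dropped from it,
and in the dimensions covered by (ii) the order $N$ is optimal up to a factor of at most $7$.
We do not prove weak type $(1,1)$ estimates, and Theorem~\ref{thm1} uses $W^s_\infty$ rather
than $W^s_2$. In these two respects \cite{CS,MaS,MM,DM1,DM3} give more for the coefficients
treated there.

The proofs use no eigenfunctions and no control distance. Following Hebisch \cite{He90}, we
regard $F(L)$ as a function of $P=e^{-L}$. The Feynman--Kac formula represents $P$ as a
mixture of Gaussian convolutions in $y$. Under \eqref{eqH} we combine this with Davies'
exponential weights \cite{Da} and a dyadic decomposition of the frequency dual to $y$, as in
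\cite{MM,DM2}. For general $a$ no such decomposition is available, and the main new step is
Proposition~\ref{prop2}. There we expand $e^{i\tau P}$ into words of Gaussians, mark in each
word at most $d_2$ letters that dominate all the others, and sum the unmarked letters back
into unitary groups. These estimates are proved in Section~\ref{sec3}. In Section~\ref{sec4}
we deduce Theorems~\ref{thm1} and~\ref{thm2} by square function arguments in the spirit of
\cite{KW}. Theorem~\ref{thm3} is proved in Section~\ref{sec5}.

\section{Notation and preliminaries}\label{sec2}

From now on $n=d_1$, $m=d_2$ and $D_y=-i\nabla_y$. For $\xi\in\R^m$ let
\[
H_\xi=-\Delta_x+a(x)[\xi]
\]
be the form sum on $L^2(\R^n)$. We define $L$ as the operator that the partial Fourier
transform in $y$ turns into the direct integral of the $H_\xi$. Its kernel is trivial. If $a$
is locally bounded, Kato's theorem applied to each $H_\xi$ shows that $L$ is the closure of
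\eqref{eqL} on $C_c^\infty$.

For $t>0$ and $A\in GL_m(\R)$, the substitution $(x,y)\mapsto(x_0+\sqrt t\,x,Ay)$ conjugates
$tL_a$ to $L_b$, where
\begin{equation}\label{eqscale}
b(x)=t\,A^{-1}a(x_0+\sqrt t\,x)(A^{-1})^{\top}.
\end{equation}
It preserves operator norms on $L^p$, as well as the constants $M$ and $K$ in \eqref{eqH}.

\begin{lemma}\label{lemapprox}
Suppose that $a_j\to a$ in $L^1_{\rm loc}$, and that $F$ is continuous on $[0,\infty)$ and
vanishes at infinity. Then $F(L_{a_j})\to F(L_a)$ strongly on $L^2$. In particular
$\|F(L_a)\|_{p\to p}\le\liminf_j\|F(L_{a_j})\|_{p\to p}$.
\end{lemma}

\begin{proof}
Fix $\xi$ and put $V_j=a_j[\xi]$, $V=a[\xi]$. Let $f,g\in C_c(\R^n)$ and let $B$ be a ball.
The Feynman--Kac formula \cite[Section 6]{Si} bounds
$|\langle (e^{t(\Delta-V_j)}-e^{t(\Delta-V)})f,g\rangle|$ by
\[
\|f\|_\infty\Big(\int|g(x)|\,\mathbb P_x(\text{the path leaves $B$ by time $t$})\,dx
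+t\|g\|_\infty\|V_j-V\|_{L^1(B)}\Big).
\]
So the semigroups converge weakly for all $t$. Being self-adjoint, they converge strongly.
Dominated convergence in $\xi$ gives the claim for $F(\lambda)=e^{-t\lambda}$, and the
Stone--Weierstrass theorem gives it in general. The last assertion follows from Fatou's lemma
and duality.
\end{proof}

We call $a$ \emph{regular} if $\varepsilon I\le a\le\varepsilon^{-1}I$ for some
$\varepsilon>0$. Any $a$ is the limit in $L^1_{\rm loc}$ of the regular coefficients
$a\one_{\{\|a\|\le j\}}+j^{-1}I$. If $a$ satisfies \eqref{eqH}, so do they, with $M+m$ vectors
and the same $K$. None of our constants will depend on $\varepsilon$.

Let $a$ be regular and put $\Phi(x)=(4\pi)^{-n/2}e^{-|x|^2/4}$. Let $\mu_{x,x'}$ be
$\Phi(x-x')$ times the distribution of the matrix $S=\int_0^1a(\omega(r))\,dr$, where $\omega$
is the Brownian bridge from $x$ to $x'$ associated with $\Delta_x$. Then
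$\mu_{x,x'}=\mu_{x',x}$, and $e^{-H_\xi}$ has the kernel
\begin{equation}\label{eqFK}
\int e^{-S[\xi]}\,d\mu_{x,x'}(S).
\end{equation}
The operator $\Gamma_S=e^{-S[D_y]}$ is convolution with the probability density
\[
\gamma_S(y)=(4\pi)^{-m/2}(\det S)^{-1/2}e^{-S^{-1}[y]/4}.
\]
Hence $e^{-tL}$ is a symmetric Markov semigroup. We use two theorems of Stein on such
semigroups \cite[Chapters III and IV]{St}. For $1<p<\infty$, with $C_p$ depending only on $p$,
\begin{gather}
\big\|\sup_{t>0}|e^{-tL}f|\big\|_p\le C_p\|f\|_p,\label{eqmax}\\
\Big\|\int_0^\infty\beta(t)Le^{-tL}f\,dt\Big\|_p\le C_p\|\beta\|_\infty\|f\|_p.\label{eqlap}
\end{gather}

The next two lemmas are standard. The second is a form of the operator Bernstein inequality,
compare \cite{AP}.

\begin{lemma}\label{lemvec}
Let $\cA_k$ be symmetric positivity preserving operators such that
$\|\sup_k\cA_kg\|_q\le C_q\|g\|_q$ for all $g\ge0$ and $1<q<\infty$. If
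$|X_kf|^2\le A^2\cA_k|f|^2$ for all $k$ and $f$, then
\[
\Big\|\Big(\sum_k|X_kf_k|^2\Big)^{1/2}\Big\|_p\le C'_pA\,
\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p,\qquad 2<p<\infty.
\]
\end{lemma}

\begin{proof}
For $g\ge0$ we have $\int g\sum_k|X_kf_k|^2\le A^2\int(\sup_k\cA_kg)\sum_k|f_k|^2$. Take the
supremum over the unit ball of $L^q$, where $q=(p/2)'$.
\end{proof}

\begin{lemma}\label{lembern}
Let $\phi$ be an entire function with $|\phi(z)|\le e^{T|\operatorname{Im}z|}$. If $A$ and $E$
are bounded operators on a Hilbert space and $A$ is self-adjoint, then
$\|\phi(A+E)\|\le e^{T\|E\|}$.
\end{lemma}

\begin{proof}
Bernstein's inequality gives $|\phi^{(k)}(0)|\le T^k$, so $\|\phi(X)\|\le e^{T\|X\|}$ for every
bounded $X$. Write $A+E=A'+iE'$ with $A',E'$ self-adjoint, and note that $\|E'\|\le\|E\|$. The
entire function $z\mapsto\phi(A'+zE')$ has exponential type at most $T\|E'\|$ and norm at most
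$1$ on $\R$. Apply the Phragm\'en--Lindel\"of theorem at $z=i$.
\end{proof}

\section{Crucial estimates}\label{sec3}

Throughout this section $a$ is regular. Kernels of entire functions of integral operators are
defined pointwise by their power series. We write $\cM_0$ for the centred Hardy--Littlewood
maximal operator in $x$.

We begin with the case \eqref{eqH}. Since $a$ is regular, the vectors $v_k$ span $\R^m$. Let
$\cM_k$ be the centred one-dimensional maximal operator in $y$ along $v_k$. Fix a real
$\chi\in C_c^\infty(\R)$, supported in $\{1/2\le|r|\le2\}$, with
$\sum_{j\in\Z}\chi(2^{-j}r)^3=1$ for $r\ne0$. Put
\[
\chi_j(\xi)=\prod_{k=1}^M\chi(2^{-j_k}v_k\cdot\xi),\qquad j\in\Z^M.
\]

\begin{proposition}\label{prop1}
Assume \eqref{eqH}. Let $T\ge1$, $t>0$, $j\in\Z^M$ and $P=e^{-tL}$. There is a convolution
operator $\cA$ with an even non-negative kernel such that $\cA g\le\cM_0\cM_1\cdots\cM_Mg$ for
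$g\ge0$, and
\[
|P\phi(P)\chi_j(D_y)f|^2\le C\,T^d\,\cA|f|^2
\]
for every entire $\phi$ with $|\phi(z)|\le e^{T|\operatorname{Im}z|}$. The constant depends
only on $d$, $M$ and $K$.
\end{proposition}

\begin{proof}
Rescaling $v_k$ and $V_k$, we may take $j=0$. Choose $m$ of the vectors $v_k$ whose
determinant has the largest modulus. By \eqref{eqscale} we may assume that they form the
standard basis and that $t=1$. By Cramer's rule all coordinates of all $v_k$ then lie in
$[-1,1]$. So $\chi_0$ is supported in $[-2,2]^m$, and its derivatives are bounded in terms of
$m$ and $M$.

Let $\xi\in\supp\chi_0$ and $\xi'\in\R^m$. Then
$|v_k\cdot\xi'|\le2m|\xi'|_\infty|v_k\cdot\xi|$ for all $k$. By \eqref{eqH}, every matrix $S$
in the support of $\mu_{x,x'}$ satisfies $S[\xi']\le4m^2K|\xi'|_\infty^2S[\xi]$. By the
Cauchy--Schwarz inequality there is $c=c(m,K)>0$ such that
\[
|S[\zeta]-S[\xi]|\le\frac{S[\xi]}{2T}\qquad\text{for }\zeta\in\C^m,\ |\zeta-\xi|_\infty\le c/T.
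\]
For these $\zeta$,
\begin{equation}\label{eqpert}
|e^{-S[\zeta]}-e^{-S[\xi]}|\le\frac{S[\xi]}{2T}\,e^{-S[\xi]/2}\le\frac1T .
\end{equation}

For $\theta\in\R^n$ with $|\theta|\le\sqrt n/T$, let $P_{\zeta,\theta}$ be the operator on
$L^2(\R^n)$ with kernel
\[
e^{\theta\cdot(x-x')}\int e^{-S[\zeta]}\,d\mu_{x,x'}(S).
\]
The mass of $\mu_{x,x'}$ is $\Phi(x-x')$, so the rows of this kernel have $L^2$ norm at most
$C$. By \eqref{eqpert} and Young's inequality, $\|P_{\zeta,\theta}-e^{-H_\xi}\|\le C/T$.
Lemma~\ref{lembern} now gives $\|\phi(P_{\zeta,\theta})\|\le C$.

Let $k(\zeta;x,x')$ be the kernel of $P_{\zeta,0}\,\phi(P_{\zeta,0})$; it is entire in
$\zeta$. The kernel of $P_{\zeta,\theta}\,\phi(P_{\zeta,\theta})$ is
$e^{\theta\cdot(x-x')}k(\zeta;x,x')$, and its rows have $L^2$ norm at most $C$. Taking
$\theta=\pm\sqrt n\,e_i/T$, $1\le i\le n$, we get
\[
\int e^{2|x-x'|/T}|k(\zeta;x,x')|^2\,dx'\le C .
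\]
Cauchy's formula on the polydisc $|\zeta-\xi|_\infty\le c/T$ then yields
\[
\int e^{2|x-x'|/T}\big|\partial_\xi^\alpha\big(\chi_0(\xi)k(\xi;x,x')\big)\big|^2\,dx'
\le C\,T^{2|\alpha|},\qquad\alpha\in\{0,1\}^m .
\]
The kernel of $P\phi(P)\chi_0(D_y)$ is $\mathcal K(x,x',y-y')$, where $\mathcal K$ is the
inverse Fourier transform of $\chi_0k$ in $\xi$. By Plancherel's theorem, for every $x$,
\[
\iint\frac{|\mathcal K(x,x',y)|^2}{w(x-x',y)}\,dx'\,dy\le C,\qquad
w(x,y)=e^{-2|x|/T}\prod_{i=1}^m\Big(1+\frac{y_i^2}{T^2}\Big)^{-1}.
\]
Hence $|P\phi(P)\chi_0(D_y)f|^2\le C\,w*|f|^2$, and $\int w=c\,T^d$. Let $\cA$ be convolution
with $w/\int w$. It is a product of commuting convolutions with symmetric decreasing
probability densities, one in $x$ and one along each of the $m$ chosen vectors. So it is
dominated by $\cM_0\cdots\cM_M$.
\end{proof}

For general coefficients we need a combinatorial lemma. The procedure in its proof is a kind
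of Gaussian elimination with pivoting. The idea of sorting configurations by a small
determining subset is familiar from linear programming in low dimension, compare \cite{Cl}.

\begin{lemma}\label{lemword}
Let $\mathcal S$ be a finite set of positive definite $m\times m$ matrices, regarded as an
alphabet. There is a set $\mathcal B$ of words $R=R_1\cdots R_l$ with $1\le l\le m$, and for
each $R\in\mathcal B$ there are sets $E_0(R),\dots,E_l(R)\subset\mathcal S$, with the following
properties.

{\rm(a)} Every non-empty word has exactly one factorization $w_0R_1w_1\cdots R_lw_l$ in which
$R\in\mathcal B$ and each $w_j$ is a possibly empty word in the alphabet $E_j(R)$.

{\rm(b)} If $S\in E_j(R)$ for some $j$, then $S\le m4^m(R_1+\dots+R_l)$.
\end{lemma}

\begin{proof}
Let $Z_r$ be the span of $e_1,\dots,e_r$. Given a word $S_1\cdots S_k$, we define vectors $z_r$
and positions $\iota(r)$ for $r=1,\dots,m$, and put $\Sigma_r=S_{\iota(1)}+\dots+S_{\iota(r)}$.
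Let $z_1=e_1$. For $r\ge2$ let $z_r$ be the vector in $e_r+Z_{r-1}$ that is orthogonal to
$Z_{r-1}$ with respect to $\Sigma_{r-1}$. Let $\iota(r)$ be the first position $i$ at which
$S_i[z_r]$ is maximal. The positions $\iota(1),\dots,\iota(m)$, which need not be distinct,
are called marked. Deleting unmarked letters changes neither the vectors $z_r$ nor the letter
selected at each step.

Let $\mathcal B$ be the set of non-empty words in which every position is marked. For
$R\in\mathcal B$, with its data $z_r$ and $\iota(r)$, let $E_j(R)$ consist of those
$S\in\mathcal S$ such that, for every $r$,
\[
S[z_r]<R_{\iota(r)}[z_r]\ \text{ if }j<\iota(r),\qquad
S[z_r]\le R_{\iota(r)}[z_r]\ \text{ if }j\ge\iota(r).
\]
Induction on $r$ shows that the marked positions of $w_0R_1w_1\cdots R_lw_l$ are exactly the
displayed ones if and only if every $w_j$ is a word in $E_j(R)$. This proves (a).

For (b), write $|\xi|_S=S[\xi]^{1/2}$, and call $S$ subordinate if
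$S[z_r]\le R_{\iota(r)}[z_r]$ for all $r$. The elements of the sets $E_j(R)$ and the letters of
$R$ are subordinate. We claim that
\[
|\xi|_S\le(2^r-1)|\xi|_{\Sigma_r}\qquad\text{for subordinate $S$ and $\xi\in Z_r$.}
\]
This is clear for $r=1$. For $r\ge2$ write $\xi=\xi'+cz_r$ with $\xi'\in Z_{r-1}$, and put
$R'=R_{\iota(r)}$. Orthogonality gives $|\xi'|_{\Sigma_{r-1}}\le|\xi|_{\Sigma_{r-1}}$. By the
induction hypothesis for $S$ and for $R'$,
\[
|\xi|_S\le|\xi'|_S+|cz_r|_{R'}\le|\xi'|_S+|\xi'|_{R'}+|\xi|_{R'}
\le\big(2(2^{r-1}-1)+1\big)|\xi|_{\Sigma_r}.
\]
This proves the claim. Since $\Sigma_m\le m(R_1+\dots+R_l)$, (b) follows.
\end{proof}

Let $W_{\rho}=\frac12(I+W_\rho^0)$, where $W_\rho^0$ is convolution in $x$ with the probability
density proportional to $e^{-|x|/\rho}$. Let $\varpi$ be the probability measure on
$(0,\infty)$ proportional to $r^{(m-1)/2}e^{-r}dr$. For $t>0$ and $T\ge1$ define
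\[
\cA_{t,T}=\frac1{m+1}\sum_{l=0}^m\int_0^\infty
W_{T\sqrt t}\,\big(\exp(-tL_{rT^2a})\,W_{T\sqrt t}\big)^l\,d\varpi(r).
\]
This is a symmetric Markov operator. We have $W_\rho g\le\cM_0g$ for $g\ge0$, and
\eqref{eqmax} holds for each $L_{rT^2a}$ with the same constant. So Minkowski's inequality
gives
\begin{equation}\label{eqAmax}
\big\|\sup_{\nu\in\Z}\cA_{2^\nu,T}\,g\big\|_q\le C_q\|g\|_q,\qquad g\ge0,\ 1<q<\infty,
\end{equation}
with $C_q$ independent of $a$ and $T$.

\begin{proposition}\label{prop2}
There is a constant $C$, depending only on $n$ and $m$, such that
\[
\big|\exp(i\tau e^{-tL})f\big|\le C\,T^{N-2}\,\cA_{t,T}|f|
\]
for all $f\in L^2$, $t>0$, $T\ge1$ and $\tau\in[-T,T]$.
\end{proposition}

\begin{proof}
By \eqref{eqscale} we may take $t=1$. Write $W=W_T$, $P^{(\rho)}=\exp(-L_{\rho a})$ and
$P=P^{(1)}$. We write $X\prec Y$ if the kernel of $X$, viewed as a measure, is bounded in
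modulus by the kernel of $Y$.

\smallskip
\emph{Step 1: reduction to a finite alphabet.}
The measures $\mu_{x,x'}$ are carried by a compact set of positive definite matrices. Replace
them by their images under a Borel map $S\mapsto S'$ that takes finitely many values and
satisfies $(1-\delta)S\le S'\le(1+\delta)S$. By \eqref{eqFK}, this changes $P^{(\rho)}$ by
$O(\delta)$ in the operator norm on $L^2$, uniformly in $\rho$. Both sides of the required
inequality converge in $L^2$ as $\delta\to0$. So it suffices to prove it when
\begin{equation}\label{eqfinite}
P^{(\rho)}=\sum_{S\in\mathcal S}B_S\otimes\Gamma_{\rho S},
\end{equation}
where $\mathcal S$ is finite and the $B_S$ are operators on $L^2(\R^n)$ with non-negative
symmetric kernels whose sum is $\Phi(x-x')$.

\smallskip
\emph{Step 2: resummation.}
Put $X_S=B_S\otimes\Gamma_S$ and $P_E=\sum_{S\in E}X_S$. Expanding $P^k$ into words and
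applying Lemma~\ref{lemword}(a), we get for $k\ge1$
\[
P^k=\sum_{R\in\mathcal B}\ \sum_{k_0+\dots+k_l=k-l}
P_{E_0}^{k_0}X_{R_1}P_{E_1}^{k_1}\cdots X_{R_l}P_{E_l}^{k_l},
\]
where $l$ is the length of $R$ and $E_j=E_j(R)$. On the simplex
$\Delta_l=\{s\in[0,1]^{l+1}:\sum s_j=1\}$ we have
$\int\prod s_j^{k_j}\,ds=\prod k_j!/(l+\sum k_j)!$. Therefore
\begin{equation}\label{eqresum}
e^{i\tau P}=I+\sum_{R\in\mathcal B}(i\tau)^l\int_{\Delta_l}
e^{i\tau s_0P_{E_0}}X_{R_1}e^{i\tau s_1P_{E_1}}\cdots X_{R_l}e^{i\tau s_lP_{E_l}}\,ds .
\end{equation}
Fix $R$ and $s$, and put $\Sigma=R_1+\dots+R_l$. After the Fourier transform in $y$, the
integrand becomes $e^{-\Sigma[\xi]}Y(\xi)$, where
\[
Y(\zeta)=e^{i\tau s_0P_{E_0}(\zeta)}B_{R_1}\cdots B_{R_l}e^{i\tau s_lP_{E_l}(\zeta)},\qquad
P_E(\zeta)=\sum_{S\in E}e^{-S[\zeta]}B_S .
\]

\smallskip
\emph{Step 3: the unitary factors.}
Let $E$ be one of the sets $E_j(R)$, and let $\zeta=\xi+i\xi'$ with $\Sigma[\xi']\le T^{-2}$.
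We show that
\begin{equation}\label{eqgap}
e^{ivP_E(\zeta)}\prec C\,T^{n+2}\,W,\qquad -T\le v\le T.
\end{equation}
For $S\in E$, Lemma~\ref{lemword}(b) gives $S[\xi']\le CT^{-2}$. Hence
\[
|e^{-S[\zeta]}-e^{-S[\xi]}|\le\big(2S[\xi]^{1/2}S[\xi']^{1/2}+S[\xi']\big)e^{S[\xi']-S[\xi]}
\le C/T .
\]
Let $|\theta|=1/T$, and let $A$ be the operator whose kernel is $e^{\theta\cdot(x-x')}$ times
that of $P_E(\zeta)$. The kernel of $A$ is at most $Ce^{|x-x'|}\Phi(x-x')$ in modulus, and
$\|A-P_E(\xi)\|\le C/T$. Since $P_E(\xi)$ is self-adjoint, Lemma~\ref{lembern} gives
$\|e^{ivA}\|\le C$ for $|v|\le T$. In the identity
\[
e^{ivA}-I=ivA-A\Big(\int_0^v(v-v')e^{iv'A}\,dv'\Big)A
\]
the kernel of $A$ is bounded, and so are the $L^2$ norms of its rows and columns. Thus the
kernel of $e^{ivA}-I$ is bounded by $CT^2$ at every point. Choosing $\theta$ in the direction
of $x-x'$, we see that the kernel of $e^{ivP_E(\zeta)}-I$ is at most $CT^2e^{-|x-x'|/T}$ in
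modulus. This is \eqref{eqgap}.

\smallskip
\emph{Step 4: the kernel in $y$.}
Let $\mathcal W_R(x,x')$ be the kernel of $WB_{R_1}W\cdots B_{R_l}W$. The kernel
$Y(\zeta;x,x')$ is entire in $\zeta$. By \eqref{eqgap}, its modulus is at most
$CT^{(n+2)(l+1)}\mathcal W_R(x,x')$ when $\Sigma[\operatorname{Im}\zeta]\le T^{-2}$. Given
$y\ne0$, shift the contour by $i\xi'$, where $\xi'=T^{-1}(\Sigma^{-1}[y])^{-1/2}\Sigma^{-1}y$.
This gives
\[
\Big|\int e^{i\xi\cdot y-\Sigma[\xi]}\,Y(\xi;x,x')\,d\xi\Big|
\le C\,T^{(n+2)(l+1)}\,\mathcal W_R(x,x')\,\frac{e^{-|\Sigma^{-1/2}y|/T}}{(\det\Sigma)^{1/2}} .
\]
The subordination formula $e^{-|z|}=\int_0^\infty(\pi r)^{-1/2}e^{-r-|z|^2/4r}\,dr$ shows that
the last fraction equals $c_mT^m\int\gamma_{rT^2\Sigma}(y)\,d\varpi(r)$. Moreover
$\Gamma_{\rho\Sigma}=\Gamma_{\rho R_1}\cdots\Gamma_{\rho R_l}$. So the term of \eqref{eqresum}
indexed by $R$ is
\[
\prec C\,T^{l+(n+2)(l+1)+m}\int_0^\infty
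W(B_{R_1}\otimes\Gamma_{rT^2R_1})W\cdots(B_{R_l}\otimes\Gamma_{rT^2R_l})W\,d\varpi(r).
\]
These majorants are positive, so we may sum them over all words $R$ of length $l$. By
\eqref{eqfinite} the integrands add up to $W(P^{(rT^2)}W)^l$. Finally, $I\prec2W$, and for
$l\le m$ the exponent of $T$ is at most $2m+(n+2)(m+1)=N-2$.
\end{proof}

\section{The multiplier theorems}\label{sec4}

Different cutoffs give equivalent norms $\|F\|_{q,s}$. We therefore assume that
$\supp\eta\subset[1/2,2]$ and $\sum_{\nu\in\Z}\eta(2^\nu\lambda)=1$ for $\lambda>0$. Put
$F_\nu=\eta\,\delta_{2^{-\nu}}F$. Since $L$ has trivial kernel, $F(L)=\sum_\nu F_\nu(2^\nu L)$
in the strong topology. It suffices to bound the finite partial sums uniformly, so all sums
over $\nu$ below are finite. By Lemma~\ref{lemapprox} we may then assume that $a$ is regular.
By duality we may assume that $p>2$, the case $p=2$ being trivial.

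Let $P_\nu=\exp(-2^\nu L)$ and
\[
Q_\nu=P_\nu-P_\nu^2=\int_{2^\nu}^{2^{\nu+1}}Le^{-tL}\,dt .
\]
Define $\phi_\nu$, supported in $[e^{-2},e^{-1/2}]$, by
$F_\nu(-\log w)=(w-w^2)^2\,w\,\phi_\nu(w)$. Then
\begin{equation}\label{eqdec}
F_\nu(2^\nu L)=Q_\nu P_\nu\phi_\nu(P_\nu)Q_\nu .
\end{equation}
By \eqref{eqlap}, the sums $\sum_\nu\pm Q_\nu$ are uniformly bounded on $L^q$ for
$1<q<\infty$. Khintchine's inequality gives
\begin{equation}\label{eqsq1}
\Big\|\Big(\sum_\nu|Q_\nu f|^2\Big)^{1/2}\Big\|_q\le C_q\|f\|_q .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\|F\|_{\infty,s}=1$, and choose $s'$ with $d(1/2-1/p)<s'<s$. The functions $\phi_\nu$ are
uniformly bounded in $W^{s'}_\infty$. A Littlewood--Paley decomposition on the line gives
$\phi_\nu=\sum_{l\ge0}\phi_{\nu,l}$, where the Fourier transform of $\phi_{\nu,l}$ is supported
in $[-2^l,2^l]$ and $\|\phi_{\nu,l}\|_\infty\le C2^{-ls'}$. Hence
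\[
|\phi_{\nu,l}(z)|\le C2^{-ls'}e^{2^l|\operatorname{Im}z|},\qquad z\in\C .
\]
Fix $l$, and consider the operators $X^l_{\nu,j}=P_\nu\phi_{\nu,l}(P_\nu)\chi_j(D_y)$ acting
diagonally on sequences indexed by $(\nu,j)$. On $L^2(\ell^2)$ this family has norm at most
$C2^{-ls'}$. By Proposition~\ref{prop1} and Lemma~\ref{lemvec}, its norm on $L^q(\ell^2)$ is at
most $C_q2^{l(d/2-s')}$ for every $2<q<\infty$. As $q\to\infty$, the exponent obtained by
interpolation on $L^p(\ell^2)$ tends to $d(1/2-1/p)-s'<0$. So the norm on $L^p(\ell^2)$ is at
most $C2^{-l\epsilon}$ for some $\epsilon>0$.

For each $k$, the sums $\sum_{j\in\Z}\pm\chi(2^{-j}v_k\cdot D_y)$ are uniformly bounded on
$L^q$, by the one-dimensional Mihlin theorem. Khintchine's inequality for $M+1$ independent
sequences of signs therefore extends \eqref{eqsq1} to
\[
\Big\|\Big(\sum_{\nu,j}|Q_\nu\chi_j(D_y)f|^2\Big)^{1/2}\Big\|_q\le C_q\|f\|_q,
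\qquad1<q<\infty .
\]
The operators $\chi_j(D_y)$ commute with $L$, and $\sum_j\chi_j^3=1$ almost everywhere. So
\eqref{eqdec} gives
\begin{align*}
\Big|\sum_\nu\langle F_\nu(2^\nu L)f,g\rangle\Big|
&\le\sum_l\Big|\sum_{\nu,j}\langle X^l_{\nu,j}Q_\nu\chi_j(D_y)f,\,Q_\nu\chi_j(D_y)g\rangle\Big|\\
&\le C\sum_l2^{-l\epsilon}\|f\|_p\|g\|_{p'} .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\|F\|_{2,N}=1$. The functions $\psi_\nu(w)=w\phi_\nu(w)$ are uniformly bounded in $W_2^N$.
Let $I_0=[-1,1]$ and $I_l=\{2^{l-1}<|\tau|\le2^l\}$ for $l\ge1$. Then
\[
\psi_\nu(P_\nu)=\sum_{l\ge0}X_\nu^l,\qquad
X^l_\nu=\frac1{2\pi}\int_{I_l}\widehat{\psi_\nu}(\tau)\,e^{i\tau P_\nu}\,d\tau ,
\]
and $\int_{I_l}|\widehat{\psi_\nu}|\le C2^{l(1/2-N)}$. Proposition~\ref{prop2} and Jensen's
inequality yield
\[
|X^l_\nu f|^2\le C2^{-3l}\,\cA_{2^\nu,2^l}|f|^2 .
\]
By \eqref{eqAmax} and Lemma~\ref{lemvec}, the family $(X_\nu^l)_\nu$ has norm at most
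$C_p2^{-3l/2}$ on $L^p(\ell^2)$. The multiplier estimate now follows from \eqref{eqdec} and
\eqref{eqsq1}, as in the preceding proof.

For $\kappa\ge N$ and $\lambda\ge0$ we can write $(1-\lambda)_+^\kappa=\psi(e^{-\lambda})$ with
a compactly supported $\psi\in W_2^N$. Markov operators are contractions on every $L^p$. Hence,
for regular $a$, Proposition~\ref{prop2} gives
\[
\|(1-tL)_+^\kappa\|_{p\to p}\le C\int|\widehat\psi(\tau)|(1+|\tau|)^{N-2}\,d\tau<\infty,
\qquad1\le p\le\infty .
\]
Lemma~\ref{lemapprox} extends this bound to all $a$.
\end{proof}

\section{Lower bounds}\label{sec5}

Part (i) of Theorem~\ref{thm3} follows from the usual transplantation argument, compare
\cite{KST,MMN}.

\begin{proof}[Proof of Theorem~\ref{thm3}{\rm(i)}]
Let $x_0$ be a Lebesgue point of $a$ at which $a(x_0)$ is invertible. Suppose that
\eqref{eqMH} holds. By \eqref{eqscale} it holds with the same constant for the coefficients
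$a(x_0+r\,\cdot)$, which converge to $a(x_0)$ in $L^1_{\rm loc}$ as $r\to0$. By
Lemma~\ref{lemapprox} and a linear change of variables, \eqref{eqMH} holds for the Laplacian
on $\R^d$ and $F(\lambda)=\eta(\lambda)e^{i\tau\lambda}$. For large $\tau$ the right-hand side
is $O(\tau^s)$, and by stationary phase the left-hand side is at least
$c\,\tau^{d|1/p-1/2|}$.
\end{proof}

For part (ii) we place many small scatterers in $\R^n$, each with its own direction of
degeneracy. The variable $y$ then records which $m-1$ scatterers a wave has visited, and this
prevents cancellation between different itineraries. We need the homogenization theorem of
Cioranescu and Murat in the following form.

\begin{lemma}\label{lemhom}
Let $n\ge3$ and let $U$ be a union of cubes of the grid $h\Z^n$. For $\varepsilon=h/j$,
$j\in\N$, let $O_\varepsilon$ be the union of the closed balls of capacity $\varepsilon^n$
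concentric with the cubes of the grid $\varepsilon\Z^n$. As $j\to\infty$, the resolvents of the
Dirichlet Laplacians on $\R^n\setminus(O_\varepsilon\cap U)$, extended by zero, converge
strongly on $L^2(\R^n)$ to the resolvents of $-\Delta+\one_U$.
\end{lemma}

\begin{proof}
We recall the argument of \cite{CM}, which is local. Let $w_\varepsilon$ vanish on each ball in
$U$, be harmonic between that ball and the sphere inscribed in its cube, and equal $1$
elsewhere. The computation in \cite{CM}, made cube by cube, shows two things. First,
$w_\varepsilon\to1$ weakly in $H^1_{\rm loc}$. Second, the part $\mu_\varepsilon$ of
$-\Delta w_\varepsilon$ carried by the inscribed spheres tends to $\one_U$ strongly in
$H^{-1}_{\rm loc}$.

The solutions $u_\varepsilon$ of the Dirichlet problems $(1-\Delta)u_\varepsilon=f$ are bounded
in $H^1$ and dominated by $(1-\Delta)^{-1}|f|$. So along a subsequence they converge to some
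$u$, weakly in $H^1$ and strongly in $L^2$. For $\varphi\in C_c^\infty$,
\[
\int\varphi\,\nabla u_\varepsilon\cdot\nabla w_\varepsilon
=\langle\mu_\varepsilon,\varphi u_\varepsilon\rangle
-\int u_\varepsilon\nabla\varphi\cdot\nabla w_\varepsilon\longrightarrow\int_U\varphi u .
\]
Testing the equation against $\varphi w_\varepsilon$ now gives $(1-\Delta+\one_U)u=f$. The
other resolvents are continuous functions of this one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}{\rm(ii)}]
\emph{Step 1: the coefficient.}
Choose a sequence $b_j$ of smooth compactly supported coefficients that is dense, in the
topology of $L^1_{\rm loc}$, among all coefficients. Let each term be repeated infinitely
often, and put
\[
a(x)=e^{-|x|^2}I+\sum_jb_j(x-x_j).
\]
Here $x_j\to\infty$ so fast that the sum is locally finite and the ball $B(x_j,j)$ meets the
support of no summand other than the $j$th. Every coefficient $b$ is then a limit of translates
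of $a$ in $L^1_{\rm loc}$.

Suppose that \eqref{eqMH} holds for $L_a$, with some $s$ and all $1<p<\infty$. Let $T$ be
large, $k=1+i/T$, $z=1+k^2$ and $F(\lambda)=(\lambda-z)^{-1}$. Then
$\|F\|_{\infty,s}\le CT^{s+1}$. By Lemma~\ref{lemapprox},
\begin{equation}\label{eqres}
\|(L_b-z)^{-1}\|_{p\to p}\le C_pT^{s+1}\qquad\text{for every coefficient }b.
\end{equation}
If $b$ is bounded, the symbol $(-\Delta+b[\xi]-z)^{-1}$ is norm continuous in $\xi$. The proof
of de Leeuw's theorem \cite[Chapter VII, Theorem 3.8]{SW} then shows that \eqref{eqres} also
holds on $\R^n\times\T^m$, where $\T=\R/\Z$. We shall deduce that $s+1\ge m(n+1)/2$.

\smallskip
\emph{Step 2: the scatterers.}
Let $h$ be small, with $1/h\in\N$, and let $\Lambda\ge4$ be large. Both will be chosen in
Step~4, depending only on $n$ and $m$. For $0\le r\le m$ let $\Omega_r\subset\R^n$ be the ball
of radius $T$ centred at $r\Lambda Te_1$. Let $U_0=[0,h]^n$ and $f=\one_{U_0}$. Let
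$U_1,\dots,U_J$ be the integer translates of $U_0$ contained in
$\Omega_1\cup\dots\cup\Omega_{m-1}$, so that $J\sim T^n$. Put
\[
v_i=(1,i,\dots,i^{m-1}),\qquad I(\xi)=\{1\le i\le J: v_i\cdot\xi=0\}.
\]
For $\xi\in\Z^m\setminus\{0\}$ the set $I(\xi)$ consists of roots of a non-zero polynomial of
degree less than $m$. Hence $|I(\xi)|\le m-1$. For $I\subset\{1,\dots,J\}$ let
\[
u_I=\Big(-\Delta-k^2-\sum_{i\in I}\one_{U_i}\Big)^{-1}f,\qquad u_*=(-\Delta-z)^{-1}f .
\]
Let $b_0$ equal $v_iv_i^{\top}$ on $U_i$ for $1\le i\le J$, and the identity matrix elsewhere.
Take $b=\rho\,\one_{O_\varepsilon}b_0$ with $\rho>0$. For $\xi\in\Z^m\setminus\{0\}$, the function
$b_0[2\pi\xi]$ vanishes on the cubes $U_i$ with $i\in I(\xi)$, and is at least $1$ elsewhere.
Let first $\rho\to\infty$ and then $\varepsilon\to0$. By monotone convergence of forms and
Lemma~\ref{lemhom}, $(-\Delta+b[2\pi\xi]-z)^{-1}f$ tends to $u_{I(\xi)}$ in $L^2$.

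We apply the periodic version of \eqref{eqres} to $f(x)g(y)$, where $g\in C^\infty(\T^m)$ and
$\int g=1$. Fatou's lemma gives
\begin{equation}\label{equpper}
\|u\|_p\le C_pT^{s+1}\|g\|_p,\qquad
u(x,y)=u_*(x)+\sum_{\xi\ne0}\hat g(\xi)e^{2\pi i\xi\cdot y}u_{I(\xi)}(x).
\end{equation}

\smallskip
\emph{Step 3: separating the itineraries.}
For $|I|\le m-1$ put $c_I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}u_{I'}$, so that
$u_I=\sum_{I'\subset I}c_{I'}$. Let $\sigma_I$ be the Haar probability measure of the subtorus
spanned by the $v_i$, $i\in I$. Its Fourier coefficient at $\xi$ is $1$ if $I\subset I(\xi)$
and $0$ otherwise. Hence
\[
u(x,y)=c_*(x)+\sum_{|I|\le m-1}c_I(x)\,(g*\sigma_I)(y),\qquad c_*=u_*-\sum_{|I|\le m-1}c_I .
\]
Let $\delta=\frac14(1+J)^{-2(m-1)}$. Choose $g$ supported in the ball of radius $\delta$ about
$0$, with $0\le g\le C\delta^{-m}$. For $|I|=m-1$ let $\xi_I\in\Z^m$ be the vector of
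coefficients of the polynomial $\prod_{i\in I}(X-i)$. Then $I(\xi_I)=I$ and
$|\xi_I|\le(1+J)^{m-1}$. Put
\[
Y_I=\{y\in\T^m:\dist(\xi_I\cdot y,\Z)\le\delta(1+J)^{m-1}\}.
\]
If $I''\subset I$, then $g*\sigma_{I''}$ is supported in $Y_I$.

There are at most $J^{m-1}$ sets $Y_I$, each of measure $2\delta(1+J)^{m-1}$. So their union
has measure at most $1/2$. Outside this union $u=c_*$, and therefore
$|c_*(x)|\le2\|u(x,\cdot)\|_1$.

Now fix $I$ with $|I|=m-1$. If $I'\ne I$ and $|I'|=m-1$, then $\hat\sigma_I$ vanishes at all
non-zero multiples of $\xi_{I'}$. Thus $\xi_{I'}\cdot y$ is uniformly distributed modulo $1$
with respect to $g*\sigma_I$. It follows that at least half the mass of $g*\sigma_I$ lies in
$Y_I\setminus\bigcup_{I'\ne I}Y_{I'}$. On this set $u-c_*=c_I\,g*\sigma_I$, because every
$I''\ne I$ with $|I''|\le m-1$ is contained in some such $I'$. These sets are pairwise
disjoint, so
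\begin{equation}\label{eqsep}
\sum_{|I|=m-1}|c_I(x)|\le2\|u(x,\cdot)-c_*(x)\|_1\le6\|u(x,\cdot)\|_1 .
\end{equation}

\smallskip
\emph{Step 4: the size of $c_I$.}
The resolvent $\mathcal R=(-\Delta-k^2)^{-1}$ is convolution with a function $G$ given by a
Hankel function. Uniformly in $T\ge1$, we have $|G(x)|\le C|x|^{2-n}$ on bounded sets, and for
large $|x|$
\begin{equation}\label{eqG}
|G(x)|\sim|x|^{-(n-1)/2}e^{-|x|/T},\qquad|\nabla G(x)|\le C|G(x)| .
\end{equation}
Let $I=\{i_1,\dots,i_{m-1}\}$ with $U_{i_r}\subset\Omega_r$, and write $\one_r$ for
multiplication by the indicator function of $U_{i_r}$. The operators
$\one_r\mathcal R\one_{r'}$ have norm at most $Ch^2$ on $L^2$ and on $L^\infty$. For small $h$
the Neumann series of $u_{I'}$ therefore converges for every $I'\subset I$. By
inclusion--exclusion,
\[
c_I=\sum\mathcal R\one_{r_j}\mathcal R\cdots\mathcal R\one_{r_1}\mathcal Rf ,
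\]
where the sum is over all finite sequences $r_1,\dots,r_j$ in $\{1,\dots,m-1\}$ in which every
value occurs.

We evaluate at $x\in\Omega_m$ and view each term as a walk $0,r_1,\dots,r_j,m$. Put
$\beta=(\Lambda T)^{-(n-1)/2}$ and $\Theta=(h^n\beta e^{-\Lambda})^m$. In this paragraph the
constants are independent of $h$, $\Lambda$ and $T$. A step from $r$ to $r'\ne r$ contributes a
factor at most $Ch^n\beta e^{-\Lambda|r-r'|}$, and a step from $r$ to $r$ contributes at most
$Ch^2$. There are three kinds of walks.
\begin{itemize}
\item The walk $0,1,\dots,m$ gives a term of modulus at least $c\,\Theta$ when $h$ is small.
Indeed, by \eqref{eqG} each factor $G$ varies only by a factor $1+O(h)$ on the domain of
integration.
\item Every other walk with $j=m-1$ has length $\sum|r-r'|\ge m+2$. Together these contribute
at most $Ce^{-2\Lambda}\Theta$.
\item A walk with $j=m-1+e$, $e\ge1$, has at least $m$ non-zero steps and length at least $m$.
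It contributes at most $C(Ch^2)^e\Theta$, and there are at most $m^{m-1+e}$ such walks. For
small $h$ the sum over $e$ is at most $Ch^2\Theta$.
\end{itemize}
We now fix $\Lambda$ large and $h$ small, and conclude that $|c_I|\ge c\,T^{-m(n-1)/2}$ on
$\Omega_m$.

\smallskip
\emph{Step 5: conclusion.}
There are at least $cT^{n(m-1)}$ sets $I$ as in Step~4, and $|\Omega_m|\sim T^n$. By
\eqref{eqsep}, H\"older's inequality and \eqref{equpper},
\[
c\,T^{m(n+1)/2}\le\|u\|_{L^1(\Omega_m\times\T^m)}\le C_pT^{s+1}(T^n\delta^{-m})^{1/p'}.
\]
Since $\delta^{-1}\le CT^{2nm}$, letting $T\to\infty$ and then $p\to1$ gives
$s+1\ge m(n+1)/2$.
\end{proof}

\section{Final remarks}

For $d_1\ge3$ and $d_2\ge2$, Theorems~\ref{thm2} and~\ref{thm3} give
\[
\frac{d_2(d_1+1)}2-1\le\sup_a\varsigma(L_a)\le(d_1+4)(d_2+1).
\]
We do not know the exact value of this supremum, nor its order of magnitude when $d_1\le2$.
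Condition \eqref{eqH} is sufficient for $\varsigma(L)\le d/2$ but not necessary, as the Engel
group shows \cite{HY}. It would be interesting to describe the coefficients for which the
Euclidean threshold holds.

Our argument gives no information on weak type $(1,1)$, since it relies on square functions
and on iterated maximal operators. We do not know whether a weak type version of
Theorem~\ref{thm2} holds for all $a$.

\end{document}
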